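# Endomorphism algebras along curves in $\mathcal A_g$ and the Zilber–Pink conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathcal A_g$ be a Hodge generic curve over $\overline{\mathbb Q}$, with $g\ge2$. We prove that, outside a finite set of points of $X$, the endomorphism algebra is a product of totally real fields of total degree at most three. If $g\ge3$ and $X$ contains one CM point, we prove that all but finitely many fibres are simple with endomorphism ring $\mathbb Z$. For almost every $g$ this is the full Zilber–Pink conjecture for such curves. No degeneration hypothesis is made. The main step is a polynomial height bound, proved by Runge's method on congruence covers.

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g\ge2$. Let $X\subset\mathcal A_g$ be a closed irreducible curve over $\overline{\mathbb Q}$ that is *Hodge generic*, meaning that it lies in no proper special subvariety. For which $s\in X(\overline{\mathbb Q})$ is the fibre $A_s$ non-simple, or more generally $\operatorname{End}(A_s)\ne\mathbb Z$? All endomorphisms are geometric.

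Ellenberg, Elsholtz, Hall and Kowalski [EEHK] and Fu [Fu] bounded the number of non-simple fibres of bounded height over a fixed number field. By Cadoret and Tamagawa [CT], there are only finitely many such fibres of bounded degree. The Zilber–Pink conjecture removes the restriction on the degree. It predicts that only finitely many points of $X$ lie on special subvarieties of codimension at least two. For $g\ge3$ this would give $\operatorname{End}(A_s)=\mathbb Z$ for all but finitely many $s$.

### Previous results

- Only finitely many fibres have CM, by the André–Oort theorem [Ts].
- For curves with totally multiplicative degeneration, Daw and Orr [DO1, DO2] proved the required Galois orbit bounds for endomorphism loci. They deduced the conjecture for $g=2$, and finiteness for simple fibres of Albert types I and II in higher dimension. Papas [Pa1] and Urbanik [Ur] have results under other degeneration hypotheses.
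- Three recent preprints of OpenAI [OAI] prove the conjecture for all Hodge generic curves in $\mathcal A_2$. Papas [Pa2] adapted their method to $Y(1)^3$.
- Daw and Papas [DP] obtain some cases in $\mathcal A_3$ without degeneration, assuming a Lang–Trotter conjecture.

For $g\ge3$ and arbitrary $X$, the only type of endomorphism algebra that I know to have been excluded is the CM type.

### New results

Call $\operatorname{End}^0(A)=\operatorname{End}(A)\otimes\mathbb Q$ **small** if it is one of the following:

1. $\mathbb Q$, $\mathbb Q\times\mathbb Q$, or a real quadratic field;
2. a product of totally real fields of total degree three, whose eigenspaces on $H_1(A,\mathbb R)$ have dimensions $2,2,2g-4$.

**Theorem A.** *For all but finitely many $s\in X(\overline{\mathbb Q})$, the algebra $\operatorname{End}^0(A_s)$ is small.*

Thus only finitely many fibres have a CM factor, a repeated factor, a factor of Albert type II, III or IV, or more than three simple factors. If $g\ge4$, only finitely many are isogenous to products of elliptic curves. If $g\ge5$ is odd, only finitely many simple fibres have extra endomorphisms. For $g=2$, Theorem A is the theorem of [OAI], with a different proof.

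One suitable fibre eliminates the remaining algebras.

**Theorem B.** *Let $g\ge3$. Suppose that some fibre over $X$ contains an abelian subvariety of CM type of dimension at least two. Then $\operatorname{End}(A_s)=\mathbb Z$ for all but finitely many $s\in X(\overline{\mathbb Q})$. In particular, only finitely many fibres are non-simple.*

Suppose $2g$ is neither a $k$-th power nor $\binom{2k}{k}$ for any odd $k>1$. Then $\operatorname{End}(A)=\mathbb Z$ forces the Mumford–Tate group to be $\mathrm{GSp}_{2g}$ [Pi, Theorem 5.14]. This gives:

**Corollary C.** *For every such $g\ge3$, including all odd $g$, the Zilber–Pink conjecture holds for every Hodge generic curve in $\mathcal A_g$ over $\overline{\mathbb Q}$ that contains a CM point.*

For example, $y^2=(x^{2g}-1)(x-u)$ is one of the families of [EEHK], and it has full symplectic monodromy [Ha]. At $u=0$ an automorphism of order $4g$ has $2g$ distinct eigenvalues on $H^1$, so this fibre has CM. Hence, for $g\ge3$, the Jacobian is non-simple for only finitely many $u\in\overline{\mathbb Q}$.

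Both theorems follow from a height bound.

**Theorem D.** *Fix a Weil height $h$ on $X$. There is a constant $c$ such that*
$$h(s)\le c\,[\mathbb Q(s):\mathbb Q]^c$$
*whenever $\operatorname{End}^0(A_s)$ is not small. Under the hypotheses of Theorem B, such a bound holds whenever $\operatorname{End}(A_s)\ne\mathbb Z$.*

I do not prove finiteness for the small algebras other than $\mathbb Q$ without the hypothesis of Theorem B.

### Method and credit

Fix an exceptional point $t$, and let $s$ be an exceptional point of very large height. At a place where $s$ is close to $t$, there is a natural isomorphism $A_s[n]\to A_t[n]$. We show that these isomorphisms equidistribute (§3). We also show that, at most such places, Frobenius gives an endomorphism of the common reduction that is compatible with the endomorphisms of both fibres (§5). For a well chosen isomorphism $A_s[n]\to A_t[n]$, no such endomorphism exists (§6).

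The use of an interior centre $t$ is due to André, Beukers and Daw–Orr–Papas; see [Pa2]. From [OAI] I take three ideas: pairing $s$ with a Frobenius conjugate, isolating finitely many isogeny correspondences, and removing a sign ambiguity by auxiliary level structures. No result of [OAI] is assumed.

In place of $G$-functions and crystalline cohomology, I use congruence covers of slowly growing level, as in [Fu] and in the spirit of [BP]. The equidistribution is a form of the Weil–Bombieri decomposition theorem [Bo]. The final step is the Pila–Zannier method, in the form of [HP].

## 2. Set-up

### 2.1 Standard tools

Write $\dagger$ for the Rosati involution, or for the adjoint under a symplectic form. Put $\|a\|^2=\operatorname{tr}(aa^\dagger)$, with the trace taken on $H_1$. This form is integral and positive definite on $\operatorname{End}(A)$.

Call $a\ne0$ *pure* if it is skew ($a^\dagger=-a$), or symmetric and traceless. Pure endomorphisms of an abelian variety are semisimple. For large $\ell$, the skew and the traceless symmetric matrices form two nontrivial irreducible representations of $\mathrm{Sp}_{2g}(\overline{\mathbb F}_\ell)$, each nondegenerate for the trace form.

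We use the following facts.

**(MW)** If $A$ is principally polarized over a number field of degree $d$, then $\operatorname{End}(A)$ has a basis of elements of norm at most $c\max(d,h_F(A))^c$, where $c=c(g)$ and $h_F$ is the Faltings height. This follows from the discriminant bound of [MW] (with its §6 for the dependence on $d$) and Minkowski's theorem.

**(Z)** A polynomial over $\overline{\mathbb F}_\ell$ of bounded degree that is not identically zero on $\mathrm{Sp}_{2g}$ vanishes on a proportion $O(1/\ell)$ of $\mathrm{Sp}_{2g}(\mathbb F_\ell)$.

Let $C\to X$ be a finite cover by a smooth curve carrying the abelian scheme $A\to C$. By André's normality theorem [An], its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. By strong approximation [MVW], the monodromy surjects onto $G_n=\mathrm{Sp}_{2g}(\mathbb Z/n)$ when all prime factors of $n$ are large. We have $h_F(A_s)\ll 1+h(s)$ for an ample height on $C$ [Pz].

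### 2.2 Three cases

Suppose that Theorem D fails. Then there is a sequence of points $s\in C(\overline{\mathbb Q})$ as in that theorem, whose heights grow faster than every power of their degrees.

Passing to a subsequence, we choose a **fixed** point $t$, a pure $b\in\operatorname{End}(A_t)$, and for each $s$ a pure $a\in\operatorname{End}(A_s)$, in one of the following ways. By (MW), in each case $\|a\|$ can be taken polynomially bounded in the degree and height of $s$.

**Case I.** The Rosati involutions of the $A_s$ are nontrivial. Take $a$ skew. We may assume that its rank and its eigenvalue multiplicities are constant along the sequence. Let $(t,b)$ be one of the pairs $(s,a)$.

In the other two cases the Rosati involutions are trivial, so each $\operatorname{End}^0(A_s)$ is a product of totally real fields.

**Case II.** These algebras are not small. We may assume that their eigenspaces have constant dimensions $2m_0\ge2m_1\ge\dots\ge2m_r$. Then
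$$r\ge2,\qquad m_1+\dots+m_r\ge3 .$$
Let $t$ be one of the points $s$. Let $a,b$ be traceless generators of $\operatorname{End}^0(A_s)$ and $\operatorname{End}^0(A_t)$, with $\operatorname{tr}(b^3)\ne0$.

**Case III.** The hypotheses of Theorem B hold. Choose $t$ so that $A_t$ has a CM subvariety $A_0$ of dimension $m\ge2$. An orthogonal decomposition of $A_0$ into simple factors gives a $\dagger$-stable product of CM fields $S\subset\operatorname{End}^0(A_0)$ of degree $2m$. Extend its elements by zero on the orthogonal complement of $A_0$.

The symmetric part $S^+$ and the identity of $A_t$ span an algebra of dimension at least three. Let $b$ be a traceless generator of it with $\operatorname{tr}(b^3)\neq0$. Let $a$ be symmetric and pure.

The condition $\operatorname{tr}(b^3)\ne0$ can be met in both cases. Indeed, over $\mathbb R$ the algebra has an idempotent $e$ of rank $2g\rho$ with $0<\rho<1/2$, and $\operatorname{tr}((e-\rho)^3)=2g\rho(1-\rho)(1-2\rho)\ne0$.

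We derive a contradiction in §§3–6.

### 2.3 Orders of magnitude

Choose a rational function $x$ whose zeros are simple, lie in $C$, and include $t$. Shrink $C$ so that
$$x:C\to U=\{q\ne0\}\subset\mathbb A^1$$
is finite étale, where $q$ is a polynomial with $q(0)\ne0$. Let $K$ be a number field over which these data, $t$ and $\operatorname{End}(A_t)$ are defined.

Let $k_s=K(s,A_s[3])$. All endomorphisms of $A_s$ are defined over $k_s$, and $[k_s:K(s)]$ is bounded. Put
$$\xi=x(s),\qquad h=h(\xi),\qquad d=[k_s:\mathbb Q],\qquad B=d+\log h .$$
Along our sequence, $h/B^k\to\infty$ for every $k$. A quantity depending on $s$ is called

- *moderate* if it is $O(B^k)$ for some $k$;
- *negligible* if it is $O(h/B^k)$ for every $k$;
- *substantial* if it is $\gg h/B^k$ for some $k$.

Moderate quantities are negligible. Bounds are uniform in any auxiliary index, and we freely discard finitely many $s$.

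A polynomial over $\overline{\mathbb Q}$ is *moderate* if its degree and the absolute logarithmic heights of its coefficients are moderate. No bound on the coefficient field is imposed. Resultants and suitably scaled factors of moderate polynomials are moderate, and their roots in one variable have moderate height. By Cramer's rule, a linear system of moderate size and height has a (nonzero) solution of moderate height if it has a (nonzero) solution at all.

Call a prime *admissible* if it exceeds a large constant and divides neither $\|a\|^2\|b\|^2$ nor the discriminants of the minimal polynomials of $a$ and $b$. Only moderately many primes are inadmissible. So there are moderate admissible primes above any moderate bound and outside any set of moderate size. By Chebotarev's theorem, we may also require them to split in a fixed number field.

A *level* is a moderate integer that is an admissible prime or a product of two distinct admissible primes.

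## 3. Equidistribution on congruence covers

Let $\mu$ be the measure on the places of $\overline{\mathbb Q}$ that gives mass $[k_w:\mathbb Q_w]/[k:\mathbb Q]$ to the places above a place $w$ of a number field $k$. Then $h(\beta)=\int\log^+|\beta|_v^{-1}\,d\mu$ for $\beta\ne0$.

Our sets of places will consist of places with $|\xi|_v<1$, weighted by
$$\lambda(\mathcal V)=\int_{\mathcal V}\log|\xi|_v^{-1}\,d\mu .$$
The total mass is $h$. Every set we use is defined at the level of some number field, so these integrals are finite sums.

Suppose that $|\beta|_v\le E_v|\xi|_v^T$ on $\mathcal V$, where $E_v\ge1$ and $\int\log E_v\,d\mu$ is moderate. Then
$$\beta=0\quad\text{or}\quad T\lambda(\mathcal V)\le h(\beta)+\text{moderate}.\tag{1}$$

Let $Y\to U$ be finite étale. Let $\tilde s\in Y$ lie above $\xi$, and $\tilde t\in Y$ above $0$. We say they are **joined at $v$** if, for every regular function $f$ on $Y$, its Taylor series $f_{\tilde t}(x)$ has $v$-adic radius of convergence greater than $|\xi|_v$ and $f_{\tilde t}(\xi)=f(\tilde s)$.

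This notion is compatible with morphisms over $U$, fibre products and Galois conjugation. Joined points lie on the same component, as one sees by taking $f$ idempotent. Applying this to the diagonal of $Y\times_UY$ shows that a point is joined to at most one point.

Call $v$ **near** if $s$ and $t$ are joined at $v$. If every point of $A_s[n]$ is joined to a point of $A_t[n]$, we get a map
$$\iota_{v,n}:A_s[n]\to A_t[n].$$
By the compatibilities above, it is a group isomorphism preserving the Weil pairing.

Spread out $A\to C\to U$ and its conjugates away from a fixed finite set of primes, with $q(0)$ a unit. Call the finite places above the remaining primes **good**. At a good place $v\nmid n$, every point of $A[n]$ above $0$ extends to a section over $\mathcal O_v[[x]]$. So points are joined exactly when they have the same reduction. At a good near place, $A_s$ and $A_t$ therefore have a common reduction $\bar A$, and $\iota_{v,n}$ is the specialization isomorphism.

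For a level $n$, fix a primitive $n$-th root of unity. Let $Y_n\to C$ be the $G_n$-cover of symplectic bases of $A[n]$. It is irreducible, and its degree $N=|G_n|\deg x$ over $U$ is moderate.

**Lemma 3.1.** *There are a rational function $y$ on $Y_n$ and an irreducible moderate polynomial $F$, of degree $N$ in $y$, with $F(x,y)=0$ and the following properties.*

1. *The polynomial $\Delta=q\cdot\operatorname{Res}_y(F,\partial_yF)$ satisfies $\Delta(0)\ne0$. Over $\{\Delta\ne0\}$, the curve $Y_n$ is $\{F=0\}$.*
2. *There are $0<r_v\le1$, with $\int\log r_v^{-1}d\mu$ moderate, such that on the disc $|x|_v<r_v$ the polynomial $\Delta$ has no zero and the $N$ series $y_{\tilde t}$ converge and are bounded by $1/r_v$.*

*Proof.* Embed $A$ in $C\times\mathbb P^M$ by a symmetric line bundle. Torsion points have canonical height zero. By the Silverman–Tate estimate [Si], those in $A_u$ have Weil height $O(1+h(x(u)))$, independently of their order. So $Y_n$ embeds in a fixed projective space, with $h(P)\ll1+h(x(P))$ for all its points.

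Choose linear forms $l_0,l_1$, with integer coefficients at most $N^2$, such that $y=l_1/l_0$ is finite and injective above $x=0$. Then $y$ generates the function field over $\overline{\mathbb Q}(x)$. Its minimal polynomial $F$ has degree $N$ in $y$, and $F(0,y)$ has $N$ distinct roots. This proves (1).

For all but finitely many $\alpha$, the roots of $F(\alpha,y)$ have height $O(h(\alpha)+\log N)$. The projective height of $F(\alpha,y)$ is $(\deg_xF)h(\alpha)+O_n(1)$. Letting $h(\alpha)\to\infty$ gives $\deg_xF=O(N)$.

Taking $\alpha$ to be roots of unity gives infinitely many points of $F=0$ of height $O(\log N)$. Any $(\deg F)^2+1$ of them determine $F$ up to a scalar, by linear equations. So $F$ is moderate.

For each $\tilde t$, the series $z=y_{\tilde t}-y(\tilde t)$ solves an equation $z=\sum f_{ij}x^iz^j$, whose right side is moderate and has $f_{00}=f_{01}=0$. By induction, the coefficient of $x^k$ in $z$ is a polynomial in the $f_{ij}$ of degree less than $2k$, with nonnegative integer coefficients. The sum of these integers is at most $c^k$ for an absolute constant $c$, because the equation with all other $f_{ij}$ equal to $1$ has a convergent solution.

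These estimates give the required radii and bounds for the series. Finally, decrease $r_v$ to be at most the absolute value of each root of $\Delta$. ∎

Since $h$ is not moderate, $\Delta(\xi)\ne0$. Regular functions on $Y_n$ lie in $\overline{\mathbb Q}[x,y,1/\Delta]$. Hence, if $|\xi|_v<r_v$, joining is a bijection between the fibres above $\xi$ and $0$, and joined points satisfy $y(\tilde s)=y_{\tilde t}(\xi)$.

The places with $|\xi|_v\ge r_v$ have moderate $\lambda$-measure, and we discard them whenever we use level $n$. By Cauchy's estimate, Taylor coefficients of $y_{\tilde t}$ of moderate order have moderate height.

**Proposition 3.2.** *For every level $n$ and every symplectic isomorphism $\iota:A_s[n]\to A_t[n]$,*
$$\lambda\{v:\iota_{v,n}=\iota\}=h/N+\text{negligible}.$$

*Proof.* Fix $\tilde s\in Y_n$ above $s$. For each of the $N$ points $\tilde t$ above $0$, let $\lambda_{\tilde t}$ be the measure of the places joining $\tilde s$ to $\tilde t$. It suffices to show that $\lambda_{\tilde t}=h/N+\text{negligible}$.

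Let $L$ be a moderate integer and put $T=LN-1$. There is a nonzero moderate polynomial $P$, with $\deg_xP<L$ and $\deg_yP<N$, such that $P(x,y_{\tilde t}(x))$ vanishes to order at least $T$ at $0$.

Put $\beta=P(\xi,y(\tilde s))$. It is nonzero, since otherwise $\xi$ would be a root of the nonzero moderate polynomial $\operatorname{Res}_y(F,P)$. Also $h(\beta)\le(L+M)h+\text{moderate}$, where $M$ is moderate and independent of $L$. The Schwarz lemma on the discs $|x|_v<r_v$ and (1) give
$$(LN-1)\lambda_{\tilde t}\le(L+M)h+\text{moderate}.$$
We may take $L$ larger than any given power of $B$. Hence $\lambda_{\tilde t}\le h/N+\text{negligible}$. The $N$ numbers $\lambda_{\tilde t}$ sum to $h$ up to a moderate error, so the reverse inequality follows. ∎

For an admissible prime $\ell$ and a symplectic $\iota:A_s[\ell]\to A_t[\ell]$, put
$$\theta(\iota)=\operatorname{tr}(\iota a\iota^{-1}b)\in\mathbb F_\ell .$$
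This is a nonzero matrix coefficient of a nontrivial irreducible representation, so it is nonconstant. By (Z), it takes each value on a proportion $O(1/\ell)$ of all $\iota$.

**Corollary 3.3.** *The near places above any one place $p\le\infty$ of $\mathbb Q$ have negligible measure, uniformly in $p$.*

*Proof.* By Galois equivariance, $\theta(\iota_{v,\ell})$ depends only on the restriction of $v$ to $k_s$. So it takes at most $d$ values for $v\mid p$. By Proposition 3.2, the measure is $O(dh/\ell)$ plus a negligible term. We may take $\ell$ larger than any given power of $B$. ∎

## 4. Curves in a product of two families

Let $(C',A',x')$ be one of the finitely many Galois conjugates of $(C,A,x)$. Let $W\subset C\times C'$ be a closed irreducible curve dominating both factors. Call $W$ an **isogeny curve** if $A$ and $A'$ become isogenous over a finite cover of $W$.

**Lemma 4.1.** *There are only finitely many isogeny curves.*

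*Proof.* Let $Z$ and $Z'$ be irreducible analytic components of the preimages of $X$ and its conjugate $X'$ in Siegel space. Let $\Gamma$ and $\Lambda$ be the stabilizers of $Z$ in $\mathrm{Sp}_{2g}(\mathbb Z)$ and $\mathrm{Sp}_{2g}(\mathbb R)$.

The group $\Gamma$ contains a monodromy group, so it is Zariski dense. Hence the Lie algebra of the closed group $\Lambda$ is an ideal. It is not everything, because $Z$ is a curve and $g\ge2$. So $\Lambda$ is discrete, and it acts properly discontinuously on $Z$ by isometries.

The quotient $\Gamma\backslash Z$ has finite area, by the Schwarz lemma applied to $C$. Therefore $[\Lambda:\Gamma]<\infty$. It follows that the elements carrying $Z$ to $Z'$ form finitely many cosets $\gamma_i\Gamma$.

On an isogeny curve the isogeny is a similitude, since the generic endomorphism ring is $\mathbb Z$. So suitable local period maps, with values in $Z$ and $Z'$, differ by some $\gamma\in\mathrm{Sp}_{2g}(\mathbb R)$. Then $\gamma Z=Z'$. Thus the Zariski closure of the image of $W$ in $X\times X'$ equals that of the image of one of the graphs $\{(z,\gamma_iz):z\in Z\}$. Since $C\times C'\to X\times X'$ is quasi-finite, the lemma follows. ∎

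**Lemma 4.2.** *Suppose $W$ is not an isogeny curve and lies in $\{Q(x,x')=0\}$, with $Q$ irreducible of degree at most $D$, where $D\ge2$. Then, for all but $D^{O(1)}$ primes $\ell$, the preimage of $W$ in $Y_\ell\times Y'_\ell$ is irreducible.*

*Proof.* After removing $D^{O(1)}$ points from the $x$-line, $W$ becomes an unramified cover $W^\circ$ of degree $O(D)$. Let $\rho,\rho'$ be the two monodromy representations of $\pi_1(W^\circ)$. By Schreier's lemma, this group is generated by lifts of polygons with $D^{O(1)}$ sides.

Cut the punctured $x$-plane and $x'$-plane along the vertical lines through the zeros of $q$ and of its conjugate. This gives finitely many fixed contractible pieces. Fix flat integral bases on all sheets above them.

By the Thom–Milnor bound, each lifted side meets the preimages of these lines in $D^{O(1)}$ connected sets. So the monodromy of each generator is a product of $D^{O(1)}$ matrices from a fixed finite set. Its entries are at most $\exp(D^{O(1)})$.

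The images of $\rho$ and $\rho'$ have index $O(D)$ in the monodromy groups of $C$ and $C'$. They are therefore Zariski dense. They also surject onto $G_\ell$ for $\ell\gg D$, because a group generated by elements of order $\ell$ has no proper subgroup of index less than $\ell$.

Suppose $(\rho,\rho')$ were not Zariski dense in $\mathrm{Sp}_{2g}^2$. By Goursat's lemma, the Lie algebra of its closure would be the graph of an inner automorphism. On a finite cover, the invariant homomorphisms from $\rho$ to $\rho'$ would then form a space of rank one. By the theorem of the fixed part this space has Hodge type $(0,0)$, and so gives an isogeny. This is excluded.

Hence $(\operatorname{tr}\rho)^2-(\operatorname{tr}\rho')^2$ is not identically zero. It is a linear form on the algebra generated by $\rho^{\otimes2}\oplus\rho'^{\otimes2}$, which is spanned by words of length bounded in terms of $g$. So it takes a nonzero integer value of size at most $\exp(D^{O(1)})$. Exclude the primes dividing this value.

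For the remaining $\ell\gg D$, suppose the image in $G_\ell^2$ is proper. By Goursat's lemma it is, modulo centres, the graph of an automorphism of $\mathrm{PSp}_{2g}(\mathbb F_\ell)$. Every such automorphism is induced by a similitude. So $\operatorname{tr}\rho\equiv\pm\operatorname{tr}\rho'\pmod \ell$ on every element, a contradiction. ∎

For each conjugate family and each isogeny curve $W$, fix a finite cover $W_1\to W$ by a smooth curve, and an isogeny $\psi:A\to A'$ over $W_1$. Then $\psi^\dagger\psi=\nu$ is a positive integer.

These are finitely many fixed data. We may therefore assume that admissible primes and good places are prime to every $\nu$. We may also assume that at good places $\psi$ extends, $W_1\to C\times C'$ stays finite, and its fibre over the section $(t,t')$ is flat. Here $t'$ is the conjugate of $t$.

## 5. Producing a Frobenius endomorphism

For an embedding $\tau:k_s\to\overline{\mathbb Q}$, we use primes to denote the $\tau$-conjugates of all the data.

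**Proposition 5.1.** *Let $\mathcal V$ be a set of near places of substantial measure. Suppose that, for each $v\in\mathcal V$, the embedding $\tau$ is the restriction of an element of the decomposition group of $v$ in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Then $(s,s')$ lies on an isogeny curve.*

*Proof.* Choose a moderate integer $\kappa$ with $\kappa\lambda(\mathcal V)\ge4h$. For $v\in\mathcal V$, transport of structure gives
$$|\xi'|_v=|\xi|_v,\qquad \theta'(\iota'_{v,\ell})=\theta(\iota_{v,\ell}).$$
Given a prime level $\ell$, fix a lift $z$ of $(s,s')$ to $Y_\ell\times Y'_\ell$. Outside a set of moderate measure, at places of $\mathcal V$ the point $z$ is joined coordinatewise to a point of the set
$$\Sigma=\{(\tilde t,\tilde t')\text{ above }(t,t'):\theta=\theta'\}.$$
We have $|\Sigma|\ll|G_\ell|^2/\ell$.

For a polynomial $P(x,x',y,y')$ and $\sigma\in\Sigma$, let $P_\sigma\in\overline{\mathbb Q}[[x,x']]$ be its expansion at $\sigma$. Put $\mathfrak m=(x,x')$.

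*Claim.* Let $L$ be a sufficiently large moderate integer and put $T=\kappa L$. Let $P$ be moderate, of degree less than $L$ in each of $x,x'$ and less than $N$ in each of $y,y'$. Let $Q(x,x')$ be moderate, possibly zero, with $Q(\xi,\xi')=0$. If $P_\sigma\in(Q)+\mathfrak m^T$ for all $\sigma\in\Sigma$, then $P(z)=0$.

To prove the claim, use linear algebra to find moderate polynomials $R_\sigma$ with $P_\sigma-QR_\sigma\in\mathfrak m^T$. At a place joining $z$ to $\sigma$, this series takes the value $P(z)$ at $(\xi,\xi')$. For large $L$ we have $h(P(z))\le3Lh+\text{moderate}$. If $P(z)\ne0$, the Schwarz lemma on a bidisc and (1) give
$$4Lh\le T\lambda(\mathcal V)\le3Lh+\text{moderate},$$
which is false. This proves the claim.

*Step 1: the pair lies on a moderate curve.* Take $Q=0$ and $\ell\gg\kappa^2$. There are $L^2N^2\ge L^2|G_\ell|^2$ unknown coefficients and at most $|\Sigma|T^2$ linear conditions. So there is a nonzero $P$ as in the claim, and $P(z)=0$.

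By the degree restrictions, $P$ is nonzero on the irreducible surface $Y_\ell\times Y'_\ell$. Eliminating $y,y'$ by resultants gives a nonzero moderate polynomial vanishing at $(\xi,\xi')$. Let $Q$ be an irreducible factor vanishing there. It involves both variables, since $h(\xi)=h(\xi')=h$ is not moderate. Let $W\subset C\times C'$ be a component of $\{Q=0\}$ through $(s,s')$.

*Step 2: this curve is an isogeny curve.* Suppose not. By Lemma 4.2, choose a new prime level $\ell\gg\kappa\deg Q$ for which the preimage $\widetilde W$ of $W$ is irreducible.

The function field of $\widetilde W$ has degree at least $|G_\ell|^2$ over that of the plane curve $Q=0$. It is spanned over that field by the monomials $y^jy'^{j'}$ with $j,j'<N$. Choose $|G_\ell|^2$ independent ones and multiply them by $1,x,\dots,x^{L-1}$. This gives $L|G_\ell|^2$ monomials that are linearly independent on $\widetilde W$.

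The ideal $(Q)+\mathfrak m^T$ has codimension at most $T\deg Q$. So the hypothesis of the claim imposes at most
$$|\Sigma|\,T\deg Q<L|G_\ell|^2$$
conditions. We obtain a moderate $P$ that is nonzero on $\widetilde W$ and vanishes at $z$.

In the coordinates $(x,x',y,y')$, the curve $\widetilde W$ gives a component of $\{F=F'=Q=0\}$. By the arithmetic Bézout theorem [BGS], this component has moderate degree and height, and so do the points where it meets $P=0$. Hence $h$ is moderate, a contradiction. ∎

At a good near place we regard $\operatorname{End}(A_s)$ and $\operatorname{End}(A_t)$ as subrings of $\operatorname{End}(\bar A)$.

**Proposition 5.2.** *Let $\mathcal V$ be a set of near places of substantial measure, and let $n$ be a level. There are a good place $v\in\mathcal V$ above a prime $p\nmid n$, a sign $\epsilon=\pm1$, and an element $\pi\in\operatorname{End}(\bar A)$ such that*
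$$\pi\text{ normalizes }\operatorname{End}^0(A_t),\qquad\pi a=\epsilon a\pi,\qquad\pi b=\epsilon b\pi,\tag{2}$$
*and $\pi^\dagger\pi=\nu p$ for one of the integers $\nu$ of §4.*

*Proof.* By Corollary 3.3, we may assume that all places of $\mathcal V$ are good and prime to $n$. There are only $d$ embeddings of $k_s$. So, keeping the measure substantial, we may assume that a single $\tau$ is the restriction of a Frobenius element over $\mathbb Q$ at every $v\in\mathcal V$.

By Proposition 5.1, $(s,s')$ lifts to a point $w$ of some $W_1$. At $v\in\mathcal V$, the pairs $(s,s')$ and $(t,t')$ have the same reduction. By the finiteness and flatness arranged in §4, $w$ has the same reduction as one of the finitely many points $w_0\in W_1(\overline{\mathbb Q})$ above $(t,t')$. Shrink $\mathcal V$ again so that $w_0$ is independent of $v$.

The common reduction of $A'_{s'}$ and $A'_{t'}$ is the Frobenius twist $\bar A^{(p)}$. The isogenies $\psi_w$ and $\psi_{w_0}$ reduce to the same isogeny $\bar\psi:\bar A\to\bar A^{(p)}$. Put
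$$\pi=\bar\psi^\dagger\circ\mathrm{Fr},$$
where $\mathrm{Fr}:\bar A\to\bar A^{(p)}$ is the relative Frobenius. Then $\pi^\dagger\pi=\nu p$.

For an endomorphism $e$ of either fibre, $\tau e$ reduces to $e^{(p)}$, and $\mathrm{Fr}\circ e=e^{(p)}\circ\mathrm{Fr}$. Hence $\pi$ normalizes $\operatorname{End}^0(A_t)$, and
$$\pi a\pi^{-1}=a_1:=\psi_w^{-1}a'\psi_w,\qquad \pi b\pi^{-1}=b_1:=\psi_{w_0}^{-1}b'\psi_{w_0}.$$
The elements $a_1,b_1$ do not depend on $v$. They are pure of the same kind and norm as $a,b$, and $\nu a_1,\nu b_1$ are integral. On $\bar A$ we have
$$\operatorname{tr}(ab)=\operatorname{tr}(a_1b_1)\qquad\text{for every }v\in\mathcal V.\tag{3}$$

Suppose $\omega=a\otimes b-a_1\otimes b_1$ is nonzero. Then $\nu^4\|\omega\|^2$ is a positive integer with moderate logarithm. For a prime level $\ell$ not dividing it, $\omega$ has nonzero image in $\operatorname{End}(A_s[\ell])\otimes\operatorname{End}(A_t[\ell])$. By irreducibility and Burnside's theorem, the function
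$$\iota\mapsto\operatorname{tr}(\iota a\iota^{-1}b)-\operatorname{tr}(\iota a_1\iota^{-1}b_1)$$
is not identically zero.

By (3), this function vanishes at $\iota_{v,\ell}$ for all $v\in\mathcal V$ prime to $\ell$. Then (Z), Proposition 3.2 and Corollary 3.3 give $\lambda(\mathcal V)\le O(h/\ell)+\text{negligible}$. For large moderate $\ell$ this is a contradiction.

So $\omega=0$. Comparing norms gives $a_1=\epsilon a$ and $b_1=\epsilon b$ with $\epsilon=\pm1$. ∎

## 6. Relative positions that admit no Frobenius

We first prove a lemma on generic positions. Let $V$ be the orthogonal sum of $g$ standard symplectic planes over $\mathbb C$. Write its endomorphisms as $g\times g$ arrays of $2\times2$ blocks. The adjoint transposes the array and takes the adjugate of each block.

Partition the planes into sets $I_0,I_1,\dots,I_r$, of which only $I_0$ may be empty. Let $p_i$ be the corresponding projectors. Put
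$$f=1-p_0,\qquad V_+=fV,\qquad m=g-|I_0|.$$
Let $J$ be $\operatorname{diag}(1,-1)$ on each plane of $V_+$, and zero on $p_0V$.

**Lemma 6.1.** *For generic $\gamma\in\mathrm{Sp}(V)$ the following hold.*

1. *If $r\ge2$, $m\ge3$ and $|I_i|\le|I_0|$ for all $i$, then the $p_i$ and the $f\gamma p_i\gamma^{-1}f$ generate $\operatorname{End}(V_+)$.*
2. *If $m\ge2$, and either $r\ge2$ or $I_0\ne\emptyset$, then these elements together with $J\gamma J\gamma^{-1}f$ generate $\operatorname{End}(V_+)$.*

*Proof.* Generation is an open condition, so one $\gamma$ suffices. Take $\gamma=\exp(zH)$ with $H\in\mathfrak{sp}(V)$. The parts $H_+=fHf\in\mathfrak{sp}(V_+)$ and $w=p_0Hf$ can be prescribed arbitrarily. We have
$$\begin{aligned}
f\gamma p_i\gamma^{-1}f&=p_i+z[H_+,p_i]+O(z^2)\quad(i\ge1),\\
f\gamma p_0\gamma^{-1}f&=z^2w^\dagger w+O(z^3),\\
J\gamma J\gamma^{-1}f&=f+z(JH_+J-H_+)+O(z^2).
\end{aligned}$$
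Letting $z\to0$, it is enough to generate $\operatorname{End}(V_+)$ by the $p_i$, the $p_iH_+p_j$ with $i\ne j$, and $w^\dagger w$. In (2) we may also use $JH_+J-H_+$.

(1) Let $w$ have real scalar blocks, forming an $|I_0|\times m$ matrix. Choose the columns within each $I_i$ orthogonal, with distinct nonzero lengths. After rotating each group generically, columns from different groups are not orthogonal.

The elements $p_iw^\dagger wp_i$ yield the projectors onto the individual planes. The other blocks of $w^\dagger w$ then yield all arrays with scalar blocks. Since $m\ge3$ and $r\ge2$, at least two unordered pairs of planes have their members in different groups. Choose the corresponding two blocks of $H_+$ to generate $M_2(\mathbb C)$.

(2) Let the $k$-th diagonal block of $H_+$ be $k\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and let all blocks above the diagonal be $\operatorname{diag}(1,2)$. Then $JH_+J-H_+$ is block diagonal with $2m$ distinct eigenvalues. In its eigenbasis, our algebra contains all diagonal matrices.

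In this basis every off-diagonal block of $H_+$ has four nonzero entries. If $I_0\neq\emptyset$, let $w$ send the basis vectors to pairwise independent vectors of one plane. Then the same holds for $w^\dagger w$. Under either hypothesis we obtain, in both directions, all matrix units along the edges of a connected graph on the $m$ planes. They generate $\operatorname{End}(V_+)$. ∎

**Proposition 6.2.** *There are a level $n$ and a symplectic isomorphism $\iota:A_s[n]\to A_t[n]$ with the following property. Suppose that $v\nmid n$ is a good place with $\iota_{v,n}=\iota$, that $\pi\in\operatorname{End}(\bar A)$ satisfies (2), and that $\chi=\pi^\dagger\pi$ is an integer prime to $n$. Then $\chi$ is a square.*

*Proof.* We use one observation repeatedly. Let $f\ne0$ be a symmetric idempotent of $\operatorname{End}^0(\bar A)$, and suppose $\pi$ acts as a scalar $z$ on $fV_\ell\bar A$. Then $z=\operatorname{tr}(\pi f)/\operatorname{tr}(f)$ is rational, and $\chi=z^2$.

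**(a) Case II, and Case I when $a$ has rank at least four and $a^2$ is not scalar.**

In Case II, let the $p_i$ be the spectral projectors of $a$, with $p_0$ of largest rank. In Case I, let $p_0$ project onto $\ker a$. Let $p_i$, for $i\ge1$, project onto the sum of the eigenspaces for a pair $\pm\alpha_i$ of nonzero eigenvalues, and let $J$ act as $\pm1$ on these eigenspaces. Define the same operators for $b$.

Let $n=\ell$ be a prime level. Over the Witt ring $W(\overline{\mathbb F}_\ell)$, both Tate modules have symplectic bases putting these operators in the standard form of Lemma 6.1. The hypotheses of part (1) hold in Case II, and those of part (2) hold in Case I.

The conclusion of that lemma follows from the nonvanishing of a fixed integer polynomial $\Phi(\gamma)$, namely a determinant of words in the generators. By (Z), choose $\iota$ so that $\Phi\ne0$ modulo $\ell$. Then $\Phi\ne0$ also for the specialization isomorphism of Tate modules.

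By (2), $\pi$ commutes with every $p_i(a)$ and $p_i(b)$, and in Case I with $J(a)J(b)$. So $\pi$ is a scalar $z$ on $V_+$, and $z^2=\chi$.

In Case I, the idempotent $f$ lies in $\mathbb Q[a]$. The same is true in Case II if $m_0>m_1$. Otherwise $\dim V_+>g$, so $z$ is a root of multiplicity greater than $g$ of the characteristic polynomial of $\pi$. That polynomial is rational of degree $2g$, so $z\in\mathbb Q$ in every case.

**(b) Case I when $a$ has rank two.**

Let $n=\ell$ be a prime level. Modulo $\ell$, the images of $a$ and $b$ are nondegenerate planes. Choose vectors $u_s,u_t$ in them with $\langle u_s,au_s\rangle\ne0$ and $\langle u_t,bu_t\rangle\ne0$. Since $g\ge2$, there is $u'\notin\operatorname{im}b$ with
$$\langle u_t,u'\rangle=\langle u_s,au_s\rangle,\qquad\langle u',bu_t\rangle\ne0 .$$
By Witt's theorem, choose $\iota$ sending $(u_s,au_s)$ to $(u_t,u')$. In $\bar A[\ell]$ we then have
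$$\operatorname{im}a\cap\operatorname{im}b=\mathbb F_\ell u,\qquad\langle u,au\rangle\ne0,\qquad\langle au,bu\rangle\ne0 .$$
Since $\pi$ preserves both images, $\pi u=zu$ for some $z\in\mathbb F_\ell^\times$.

If $\epsilon=-1$, the two nonzero pairings give $\chi\equiv-z^2$ and $\chi\equiv z^2$, which is impossible. So $\epsilon=1$.

Let $f\in\mathbb Q[a]$ be the projector onto the image of $a$. Then $\pi$ commutes with the traceless endomorphisms $a$ and $fbf$ of the plane $fV_\ell\bar A$. These are linearly independent, even modulo $\ell$, because $\langle au,bu\rangle\ne0$. So $\pi$ is scalar on this plane.

**(c) Case I when $a^2=D$ and $b^2=D'$ are scalars.**

Let $\ell$ be a prime level. Let $R$ be either $\mathbb F_\ell^g$ or $\mathbb F_\ell[\varepsilon]/(\varepsilon^g)$. Let $c$ be a generator of $R$ such that $\delta=c^2-4DD'$ is a unit.

Choose a linear form $\phi$ on $R$ such that $\phi(uu')$ is a nondegenerate pairing. Give $R^2$ the symplectic form $\phi\circ\det$. The adjoint on $M_2(R)$ is then the adjugate.

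The equation $u^2+cw-Dw^2=D'$ has a solution in $R$. Indeed, it defines a smooth affine conic, which has points over the residue fields, and Hensel's lemma applies. Put
$$a_0=\begin{pmatrix}0&D\\1&0\end{pmatrix},\qquad b_0=\begin{pmatrix}u&c-Dw\\w&-u\end{pmatrix}.$$
These matrices are skew, and
$$a_0^2=D,\qquad b_0^2=D',\qquad a_0b_0+b_0a_0=c,\qquad[a_0,b_0]^2=\delta .$$
Since $c$ generates $R$ and $\delta$ is a unit, they generate $M_2(R)$ over $\mathbb F_\ell$. So their commutant is $R$, and the elements anticommuting with both form $R\,[a_0,b_0]$.

Skew matrices with a given nonzero scalar square form one conjugacy class under $G_\ell$. They correspond to Lagrangian splittings, or to hermitian structures over $\mathbb F_{\ell^2}$. So we can choose $\iota$ modulo $\ell$ such that $(\bar A[\ell],a,b)\cong(R^2,a_0,b_0)$. We do this at two primes, and take $n=\ell_1\ell_2$.

At $\ell_1$, take $R=\mathbb F_{\ell_1}^g$. Choose $c$ so that one coordinate of $\delta$ is a square and another is not. If $\epsilon=-1$, then $\pi\equiv z[a_0,b_0]$ with $z\in R$, so $\chi\equiv-z^2\delta$. This is impossible, since $\chi$ is a nonzero scalar. Hence $\epsilon=1$.

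At $\ell_2$, take $R=\mathbb F_{\ell_2}[\varepsilon]/(\varepsilon^g)$ and $c=\varepsilon$. By reduction modulo $\ell_2$, the commutant of $a$ and $b$ on $V_{\ell_2}\bar A$ has dimension at most $g$. It contains $\mathbb Q_{\ell_2}[ab+ba]$, which has dimension at least $g$, so the two are equal. Thus $\pi$ is symmetric, and $\pi^2=\chi$.

Modulo $\ell_2$, the element $\pi$ is a unit of the local ring $R$, so $\operatorname{tr}\pi\ne0$. If $\chi$ were not a square, the eigenvalues $\pm\sqrt\chi$ would have equal multiplicity and the trace would vanish.

**(d) Case III.**

Here $\epsilon=1$, since $\operatorname{tr}(b^3)\ne0$. So $\pi$ commutes with $S^+$. The centralizer of $S^+$ in $\operatorname{End}^0(A_0)$ is $S$, because it acts complex linearly on the $m$ real eigenplanes of $S^+$ and so has dimension at most $2m$. By (2), $\pi$ normalizes $S$.

Let $n=\ell$ be a prime level that splits completely in $S$. Then $T_\ell A_0$ is the sum of the eigenplanes $P_1,\dots,P_m$ of $S^+$. Each plane contains a pair of eigenlines of $S$. The element $\pi$ preserves each plane and each unordered pair of lines.

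Let $a_{1j}:P_j\to P_1$ be the blocks of $\iota a\iota^{-1}$. For $j\ge2$, the function $\det a_{1j}$ of $\iota$ is not identically zero. To see this, identify two symplectic planes in distinct eigenspaces of $a$ over $\overline{\mathbb F}_\ell$. The block of $a$ between the diagonal and antidiagonal planes in their sum is invertible.

By (Z), choose $\iota$ with all $a_{1j}$ invertible for $j\ge2$. Then modify $\iota$ by an element of $\mathrm{SL}(P_2/\ell)$. Since this group is doubly transitive on lines, we can arrange that the image under $a_{12}$ of the pair of lines in $P_2/\ell$ shares exactly one line with the pair in $P_1/\ell$.

The element $\pi$ commutes with the blocks $a_{1j}$. Modulo $\ell$ it must fix the shared line, so it swaps neither pair. On the Tate module it therefore fixes at least three distinct lines of $P_1$, and is scalar on $P_1$. The maps $a_{1j}$ show that it is the same scalar on all of $V_\ell A_0$. ∎

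**Proof of Theorem D.** Take $n$ and $\iota$ from Proposition 6.2. By Proposition 3.2, the set $\{v:\iota_{v,n}=\iota\}$ has substantial measure. Proposition 5.2 gives a good place in this set and an element $\pi$ satisfying (2), with $\pi^\dagger\pi=\nu p$ prime to $n$. By Proposition 6.2, $\nu p$ is a square. This is impossible, since $p\nmid\nu$. ∎

## 7. From heights to finiteness

**Proof of Theorems A and B.** Suppose that infinitely many points $s$ violate one of the theorems. Each has a pure endomorphism $a$. If $g=2$, the algebra is not small, and so we can take $a$ skew. We may assume that all the $a$ are of the same kind.

By Theorem D and Northcott's theorem, $d\to\infty$. By Theorem D and (MW), we may take $\|a\|\le d^{O(1)}$.

Represent each conjugate of $A_s$ over $K$ by a period matrix $\Omega$ in Siegel's fundamental domain $\mathcal F$. This gives $\gg d$ distinct matrices. Masser's matrix lemma (see [Au]) gives
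$$\|\operatorname{Im}\Omega\|\ll d\max(1,h_F(A_s))\le d^{O(1)}.$$
The Gram matrix of the Riemann form on $\mathbb Z^{2g}$, and its inverse, therefore have entries at most $d^{O(1)}$. The norm $\|a\|$ is the Hilbert–Schmidt norm for that form. So each conjugate of $a$ is an integer matrix with entries at most $d^{O(1)}$.

Consider the set of pairs $(a,\Omega)$, where $\Omega\in\mathcal F$ lies above $X$, and $a$ is a real pure matrix of our kind commuting with the complex structure of $\Omega$. It is definable in $\mathbb R_{\mathrm{an},\exp}$ by [PS].

We apply [HP, Corollary 7.2]. It says that for a definable set and $\eta>0$ there is $c$ with the following property. If the points whose first component is rational of height at most $H$ have more than $cH^\eta$ distinct second components, then the set contains a definable path with semialgebraic first component and nonconstant second component.

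For large $d$ we obtain such a path $(a(u),\Omega(u))$. After restricting to a subinterval, it is real analytic.

Let $\mathcal L$ be the complex Lagrangian Grassmannian, and let $L(u)\in\mathcal L$ be the Hodge subspace of $\Omega(u)$. Let $I$ be the complex Zariski closure of the path $(a(u),L(u))$. It is irreducible, its first projection has dimension at most one, and $aL\subset L$ holds on $I$.

Fix a point $(a,L)$ of the path, and write $a^\dagger=\pm a$. The tangent space of $\mathcal L$ at $L$ consists of the symmetric bilinear forms $\beta$ on $L$. Those tangent to the locus of $a$-stable Lagrangians satisfy $\beta(av,v')=\beta(v,a^\dagger v')$. Diagonalizing $a$ on $L$, with eigenvalues $\alpha_1,\dots,\alpha_g$, these conditions become
$$(\alpha_i\mp\alpha_j)\,\beta_{ij}=0\qquad(i\le j).$$

If $a$ is symmetric, the $\alpha_i$ are not all equal, and we get at least $g-1\ge2$ independent conditions. If $a$ is skew, say with $\alpha_1\ne0$, we get the condition $(1,1)$ and at least one of $(1,2)$ and $(2,2)$. In both cases the fibre dimension theorem gives
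$$\dim I\le1+(\dim\mathcal L-2)<\dim\mathcal L .$$

So the nonconstant arc $L(u)$ lies in a proper algebraic subvariety of $\mathcal L$. By the identity theorem, so does an irreducible analytic component $Z$ of the preimage of $X$. But $Z$ is stable under a Zariski dense subgroup of $\mathrm{Sp}_{2g}$, so it is Zariski dense in $\mathcal L$. This contradiction proves both theorems. ∎
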